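\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
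\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Tight closure and $F$-nilpotent rings in dimension two]{Tight closure, plus closure, and $F$-nilpotent rings in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that tight closure equals plus closure in excellent two-dimensional domains whose closed points have residue fields algebraic over $\Fp$, and that this fails in every higher dimension. For a complete normal local ring of dimension two with residue field $\Fpbar$, we show that tight closure equals Frobenius closure exactly when all covers that are \'etale on the punctured spectrum are $F$-nilpotent. As applications, tight closure equals Frobenius closure in the supersingular cubical cones over any field, and Hilbert--Kunz multiplicities are rational in dimension two when the residue field is algebraic over $\Fp$.
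\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an excellent domain of prime characteristic $p>0$, and let $R^+$ be its integral closure in an algebraic closure of its fraction field. The Frobenius closure, plus closure, and tight closure of an ideal $I$ satisfy
\[
I^F\subseteq I^+:=IR^+\cap R\subseteq I^*.
\]
Both inclusions are well understood for parameter ideals of a local ring. Smith proved that $\fq^+=\fq^*$ always holds \cite{Smi94}. Polstra and Quy proved that $\fq^F=\fq^*$ for all parameter ideals exactly when $R$ is $F$-nilpotent \cite{PQ19}. The class of $F$-nilpotent rings originates in \cite{BB05}. Its relation to Hodge theory is studied in \cite{ST17,DW26}, and Kenkel, Maddox, Polstra, and Simpson established its behavior under faithfully flat maps and the openness of its locus \cite{KMPS}. See \cite{MM26} for a survey. This article concerns the two inclusions for arbitrary ideals.

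Whether $I^+=I^*$ for every ideal is one of the original questions of tight closure theory \cite{Hoc94}. Brenner and Monsky answered it negatively with a two-dimensional ring over a field transcendental over $\mathbb{F}_2$ \cite{BM10}. Their example does not decide the question over finite fields. There, Brenner had proved equality for homogeneous ideals in two-dimensional standard graded domains \cite{Bre06c}, using Harder--Narasimhan filtrations on the associated projective curve. Our first theorem removes all grading hypotheses and shows that dimension two is the limit.

\begin{Theoremx}\label{thmA}
Let $p$ be a prime.
\begin{enumerate}
\item Let $R$ be an excellent domain of characteristic $p$ and dimension at most two whose residue fields at maximal ideals are algebraic over $\Fp$. Then $N^*_M=N^+_M$ for all finitely generated modules $N\subseteq M$. In particular $I^*=IR^+\cap R$ for every ideal $I$.
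\item For every $d\geq 3$ there is a normal domain of dimension $d$, finitely generated over a finite field of characteristic $p$, with a three-generated ideal $I$ such that $I^*\neq I^+$.
\end{enumerate}
\end{Theoremx}

The comparison with Frobenius closure is governed by a permanence property of $F$-nilpotence. Call a finite extension of normal local domains of dimension two a \emph{quasi-\'etale cover} if it is \'etale over the punctured spectrum.

\begin{Theoremx}\label{thmB}
Let $(R,\fm,k)$ be a complete normal local domain of characteristic $p$ and dimension two with $k=\Fpbar$. The following are equivalent:
\begin{enumerate}
\item $I^*=I^F$ for every $\fm$-primary ideal $I$;
\item for every field $K\supseteq k$, one has $N^*_M=N^F_M$ for all finitely generated modules $N\subseteq M$ over $R\,\widehat\otimes_kK$;
\item every quasi-\'etale cover of $R$ is $F$-nilpotent;
\item every Galois quasi-\'etale cover of $R$ has degree prime to $p$.
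\end{enumerate}
\end{Theoremx}

It follows that $I^*=I^F$ for every ideal of $K[[x,y,z]]/(x^3+y^3+z^3)$, where $K$ is any field of characteristic $p\equiv2\pmod 3$; see Corollary~\ref{cubic}. McDermott studied this problem in \cite{McD00} and settled it for certain classes of ideals. Brenner settled it for homogeneous primary ideals \cite{Bre05}.

Theorem~\ref{thmA}(1) and Theorem~\ref{thmB} both rest on part (1) of the following result.

\begin{Theoremx}\label{thmC}
Let $(R,\fm,k)$ be a complete normal local domain of characteristic $p$ and dimension two, with $k$ algebraic over $\Fp$.
\begin{enumerate}
\item The Frobenius pullbacks of a vector bundle on the punctured spectrum are eventually periodic, and the bundle becomes trivial on a finite cover.
\item The ring $R^+$ is coherent.
\item If $I$ is $\fm$-primary, then $\ell(R/I^{[p^e]})=\alpha p^{2e}+\gamma(e)$ with $\alpha\in\mathbb{Q}$ and $\gamma$ eventually periodic.
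\item If $k$ is finite, then for each $n$ the Frobenius test exponents of the $n$-generated ideals of $R$ are bounded.
\end{enumerate}
\end{Theoremx}

Part (2) treats the case left by Aberbach and Hochster, who showed that $R^+$ is not coherent in higher dimensions or over other residue fields \cite{AH97}. Part (3) implies that Hilbert--Kunz multiplicities are rational in all two-dimensional local rings of characteristic $p$ with residue field algebraic over $\Fp$. In the graded case rationality is due to Brenner and Trivedi \cite{Bre06b,Tri05}, and periodicity over finite fields to Brenner \cite{Bre07}. Part (4) answers, for these rings, a question that Brenner posed and treated in the graded case in \cite{Bre06a}. He also showed there that the bound must depend on $n$.

The use of syzygy bundles, and of Frobenius periodicity in the manner of Lange and Stuhler \cite{LS77}, is taken from Brenner's work. On a projective curve, periodicity requires strong semistability and degree zero. Our observation is that on the punctured spectrum it requires nothing. The techniques developed by Dieterich and Yoshino for the Brauer--Thrall conjectures \cite{Die87,Yos90} show that, over a finite residue field, there are only finitely many reflexive modules of each rank, and Frobenius pullback preserves rank. The passage to an arbitrary field $K$ in Theorem~\ref{thmB} uses Hrushovski's twisted Lang--Weil theorem. Theorem~\ref{thmA}(2) is derived from Totaro's nef line bundles that are not semiample \cite{Tot09}. We do not decide whether Hilbert--Kunz multiplicities in dimension two are rational over transcendental residue fields.

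Section~\ref{prelim} translates the three closure operations into statements about cohomology classes. Section~\ref{reflexive} proves Theorem~\ref{thmC}, Section~\ref{plus} proves Theorem~\ref{thmA}, and Section~\ref{permanence} proves Theorem~\ref{thmB}.

\section{Preliminary results}\label{prelim}

\subsection{Closure operations and $F$-nilpotent rings}

Let $R$ be a Noetherian domain of characteristic $p$. The letter $q$ denotes a power $p^e$. For $u\in R^b$ let $u^q$ be the coordinatewise power, and for a submodule $N\subseteq R^b$ let $N^{[q]}$ be generated by the $n^q$ with $n\in N$. Then
\begin{itemize}
\item $u\in N^F$ if $u^q\in N^{[q]}$ for some $q$;
\item $u\in N^+$ if $u\in NR^+\subseteq (R^+)^b$;
\item $u\in N^*$ if there is $c\neq0$ with $cu^q\in N^{[q]}$ for all $q\gg0$.
\end{itemize}
Closures in a finitely generated module are computed by taking preimages in a free module, so we only consider submodules of free modules. One has $N^F\subseteq N^+\subseteq N^*$. Membership in tight closure persists under injective maps of domains, and $N^*=N$ when $R$ is regular. See \cite{HH90} for these facts.

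Let $(R,\fm)$ be local of dimension $d$. The submodule $0^*_{H^d_\fm(R)}$ consists of the classes $\eta$ for which some $c\neq0$ kills $F^e(\eta)$ for all $e\gg0$. The ring is \emph{$F$-nilpotent} if Frobenius acts nilpotently on $0^*_{H^d_\fm(R)}$ and on $H^i_\fm(R)$ for $i<d$. For a normal ring of dimension two the condition for $i<d$ is automatic.

\begin{theorem}[{\cite{Smi94}}]\label{smith}
Let $(R,\fm)$ be a complete local domain of characteristic $p$ and dimension $d$. Every element of $0^*_{H^d_\fm(R)}$ maps to zero in $H^d_\fm(S)$ for some module-finite extension domain $S$.
\end{theorem}

\subsection{Vector bundles on the punctured spectrum}

\begin{definition}
A \emph{surface germ} is a complete normal local domain $(R,\fm,k)$ of characteristic $p$ and dimension two with $k$ perfect. We write $U=\Spec(R)\setminus\{\fm\}$. A \emph{cover} of $R$ is a module-finite extension $R\subseteq S$ with $S$ a normal domain, and we write $V$ for the punctured spectrum of $S$.
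\end{definition}

A surface germ is $F$-finite, and its covers are surface germs. The scheme $U$ is regular of dimension one, so the maps $V\to U$ and $F\colon U\to U$ are flat. The functor $\Gamma(U,-)$ identifies vector bundles on $U$ with finitely generated reflexive $R$-modules, and these are the maximal Cohen--Macaulay modules. The Krull--Schmidt theorem holds for them. In particular, a bundle has finitely many direct summands up to isomorphism, and a summand of a trivial bundle is trivial. If $M=\Gamma(U,\cE)$, then $H^1(U,\cE)=H^2_\fm(M)$ is Artinian.

\begin{definition}
Let $\cE$ be a vector bundle on $U$. A class $\eta\in H^1(U,\cE)$ is \emph{nilpotent} if $F^{e*}\eta\in H^1(U,F^{e*}\cE)$ is zero for some $e$. It is \emph{tight} if there is $c\neq0$ with $cF^{e*}\eta=0$ for all $e\gg0$.
\end{definition}

Let $N\subseteq R^b$ be the image of a map $R^a\to R^b$. Restricting to $U$ gives an exact sequence of vector bundles
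\begin{equation}\label{syz}
0\to\cS\to\cO_U^a\to\cN\to0,\qquad \cN\subseteq\cO_U^b.
\end{equation}
We call $\cS$ the \emph{syzygy bundle}, and we write $\delta\colon\Gamma(U,\cN)\to H^1(U,\cS)$ for the connecting map.

\begin{lemma}\label{dictionary}
One has $N^*\subseteq\Gamma(U,\cN)$. For $u\in\Gamma(U,\cN)$:
\begin{enumerate}
\item $\Ann(F^{e*}\delta u)=(N^{[q]}:_Ru^q)$, so $u\in N^*$ if and only if $\delta u$ is tight, and $u\in N^F$ if and only if $\delta u$ is nilpotent;
\item for a cover $S$, one has $u\in NS$ if and only if $\delta u$ pulls back to zero on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion holds because the local rings of $U$ are regular. By flatness, the pullbacks of \eqref{syz} along $F^e$ and along $V\to U$ are the corresponding sequences for $N^{[q]}$ and for $NS$. Since $\Gamma(U,\cO_U)=R$ and $\Gamma(V,\cO_V)=S$, the kernels of their connecting maps are $N^{[q]}$ and $NS$.
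\end{proof}

Conversely, every cohomology class comes from an ideal.

\begin{lemma}\label{realize}
Let $0\neq\eta\in H^1(U,\cE)$. There are an $\fm$-primary ideal $I$, generators of $I$ with syzygy bundle $\cE\oplus\cE^\vee$, and $u\in R$ such that $\delta u=(\eta,0)$.
\end{lemma}

\begin{proof}
The bundle $\cS=\cE\oplus\cE^\vee$ has trivial determinant. Let $r$ be its rank, put $M=\Gamma(U,\cS^\vee)$, and choose $t$ with $\fm^t\eta=0$. By Bourbaki's theorem \cite[VII, \S4.9]{Bou}, the torsion-free module $\fm^tM$ has a free submodule $G$ of rank $r-1$ with torsion-free quotient $J$. On $U$ the module $J$ is the line bundle $\det\cS^\vee\cong\cO_U$, so $J$ is isomorphic to an ideal of finite colength.

Take a basis of $G$ together with lifts of a system of parameters contained in $J$. These $r+1$ elements of $\fm^tM$ generate $\cS^\vee$ on $U$. The kernel of $\cO_U^{r+1}\to\cS^\vee$ is a line bundle, and it is trivial by comparing determinants. Dualizing gives
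\[
0\to\cS\to\cO_U^{r+1}\to\cO_U\to0.
\]
The entries of the last map generate an ideal $I$ of finite colength. The components of the first map lie in $\fm^tM$, so they kill $(\eta,0)$. Hence $(\eta,0)=\delta u$ for some $u\in R$. Finally, $I\neq R$ because $\eta\neq0$.
\end{proof}

Every nonzero $c\in\fm$ has $R_c$ regular, so some power of $c$ is a test element \cite[Theorem~6.1]{HH94}. The two lemmas therefore give an integer $t$, depending only on $R$, such that
\begin{equation}\label{test}
\fm^t\eta=0\quad\text{for every tight class }\eta.
\end{equation}
In particular $0^*_{H^2_\fm(R)}$ has finite length.

\section{Frobenius actions on reflexive modules}\label{reflexive}

Throughout this section $(R,\fm,k)$ is a surface germ. The first two lemmas are known: see \cite{Die87} and \cite[Chapter~6]{Yos90} for the first, and \cite{Tak14} for the second. We include proofs because everything else depends on them.

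\begin{lemma}\label{faithful}
There is a system of parameters of $R$ that annihilates $\Ext^1_R(M,-)$ for every reflexive module $M$.
\end{lemma}

\begin{proof}
It suffices to find, for each height one prime $\fp$, an element $c\notin\fp$ such that multiplication by $c$ on any reflexive module factors through a free module.

The module $\Omega=\Omega_{R/\Fp}$ is finitely generated, and it is spanned by the differentials of elements of $\fm$. The ring $R_\fp$ is a discrete valuation ring whose residue field $\kappa$ is finite over $k((t))$. Thus $\Omega\otimes\kappa$ has dimension at most two. Choose $x,y\in\fm$ with $x\neq0$ such that $dx,dy$ span it. Choose $b\in\fm$ lying in exactly those minimal primes of $(x)$ that do not contain $y$. After replacing $y$ by $y+b^p$, we may assume that $x,y$ is a system of parameters.

Now $R$ is finite over $A=k[[x,y]]$, and $(\Omega_{R/A})_\fp=0$. Let $D$ be the kernel of the multiplication map $\mu\colon R\otimes_AR\to R$. Since $D/D^2=\Omega_{R/A}$, Nakayama's lemma shows that $D$ vanishes at the prime $\mu^{-1}(\fp)$. So there is $\theta=\sum a_i\otimes b_i$ with $\theta D=0$ and $c:=\mu(\theta)\notin\fp$.

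A reflexive $R$-module $M$ is free over $A$, so $R\otimes_AM$ is free over $R$. The map $M\to R\otimes_AM$ given by $m\mapsto\sum a_i\otimes b_im$ is $R$-linear because $\theta D=0$. Its composition with $R\otimes_AM\to M$ is multiplication by $c$.
\end{proof}

\begin{lemma}\label{summand}
Let $x,y$ be as in Lemma~\ref{faithful}. Every reflexive module $M$ is a direct summand of a second syzygy of the finite length module $M/(x,y)M$.
\end{lemma}

\begin{proof}
Choose an exact sequence $0\to M_1\to G_0\to M\to0$ with $G_0$ free. Extend $G_0\to M/xM$ to a free resolution $G_\bullet$ of $M/xM$, with first and second syzygies $Z_1$ and $Z_2$. The extension
\[
0\to M_1\to Z_1\to xM\cong M\to0
\]
is $x$ times the chosen one, so it splits. Thus $Z_1\cong M\oplus M_1$, and $Z_1$ is reflexive.

Since $y$ is regular on $M/xM$, the mapping cone of $y$ on $G_\bullet$ resolves $M/(x,y)M$. Its second syzygy is the pushout of $0\to Z_2\to G_1\to Z_1\to0$ along $\pm y\colon Z_2\to Z_2$. As $y$ kills $\Ext^1_R(Z_1,Z_2)$, this pushout is $Z_1\oplus Z_2$.
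\end{proof}

\begin{proposition}\label{finite}
If $k$ is finite, then $U$ carries finitely many vector bundles of each rank, up to isomorphism.
\end{proposition}

\begin{proof}
If $M$ is reflexive of rank $r$, then $M/(x,y)M$ has length $r\cdot\ell(R/(x,y))$. The ring $R/(x,y)$ is finite, so it has finitely many modules of this length. Their second syzygies are unique up to free summands. By Lemma~\ref{summand} and Krull--Schmidt, there are finitely many possibilities for $M$.
\end{proof}

To handle infinite residue fields we use Artin's algebraization theorem for isolated singularities \cite[Theorem~3.8]{Art69}. It shows that a surface germ is the completion of a finitely generated $k$-algebra $B$ at a maximal ideal $\fn$ with residue field $k$.

\begin{theorem}\label{periodic}
Assume that $k$ is algebraic over $\Fp$, and let $\cE$ be a vector bundle on $U$.
\begin{enumerate}
\item There are $a<b$ with $F^{a*}\cE\cong F^{b*}\cE$.
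\item There is a Galois quasi-\'etale cover $S$ such that $F^{a*}\cE$ is trivial on $V$. Consequently $\cE$ is trivial on the punctured spectrum of the cover $S^{1/p^a}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $M=\Gamma(U,\cE)$ and $T=M/(x,y)M$, and write $R=\widehat{B_\fn}$ as above. The algebra $B$, the point $\fn$, and the finite length module $T$ are defined over a finite subfield $k_1\subseteq k$. Completing gives a flat local map $(R_1,\fm_1,k_1)\to R$ with $\fm_1R=\fm$, and a finite length $R_1$-module $T_1$ with $T=R\otimes_{R_1}T_1$. By faithful flatness $R_1$ is normal, so it is a surface germ.

By Lemma~\ref{summand}, $\cE$ is a summand of the pullback of a bundle $\cE_1$ on the punctured spectrum of $R_1$, namely a second syzygy of $T_1$. The bundles $F^{e*}\cE_1$ all have the same rank, so they lie in finitely many isomorphism classes by Proposition~\ref{finite}. Each $F^{e*}\cE$ is a summand of the pullback of one of them. Hence the $F^{e*}\cE$ lie in finitely many isomorphism classes, which proves (1).

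For (2) we follow \cite{LS77}. The bundle
\begin{equation}\label{W}
\cW=\bigoplus_{j=a}^{b-1}F^{j*}\cE
\end{equation}
admits an isomorphism $\varphi\colon F^*\cW\to\cW$. Consider the $U$-scheme of bases $(w_i)$ of $\cW$ with $\varphi(F^*w_i)=w_i$. Locally $\varphi$ is an invertible $r\times r$ matrix $A$, and this scheme is $\{g\in\mathrm{GL}_r : Ag^{(p)}=g\}$. This is a pullback of the Lang isogeny, so it is an \'etale $\mathrm{GL}_r(\Fp)$-torsor. Let $V$ be a connected component and let $S$ be the normalization of $R$ in its function field. Then $\cW$ is trivial on $V$, and so is its summand $F^{a*}\cE$.
\end{proof}

This is Theorem~\ref{thmC}(1). The remaining parts are the next three corollaries.

\begin{corollary}\label{coherent}
If $k$ is algebraic over $\Fp$, then the kernel of every map $(R^+)^a\to(R^+)^b$ is free of finite rank. In particular $R^+$ is coherent.
\end{corollary}

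\begin{proof}
The map is defined over a cover $S$. By Theorem~\ref{periodic} we may enlarge $S$ so that the syzygy bundle is trivial. For every cover $S'$ of $S$, the kernel over $S'$ is the module of sections of the pullback of this bundle, so it is free on the same basis. The ring $R^+$ is the directed union of the rings $S'$.
\end{proof}

\begin{corollary}\label{HK}
Let $k$ be algebraic over $\Fp$ and let $I$ be $\fm$-primary. Then $\ell(R/I^{[p^e]})=\alpha p^{2e}+\gamma(e)$ with $\alpha\in\mathbb{Q}$ and $\gamma$ eventually periodic.
\end{corollary}

\begin{proof}
Let $\cS$ be the syzygy bundle of $n$ generators of $I$. For a reflexive module $M$ put $h_e(M)=\ell(M/I^{[q]}M)$ and $K_e(M)=\Gamma(U,F^{e*}\cS\otimes M)$. There is an exact sequence
\[
0\to K_e(M)\to M^n\to M\to M/I^{[q]}M\to0.
\]
Given an exact sequence $0\to M'\to M\to M''\to0$ of reflexive modules, the snake lemma yields
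\[
h_e(M')+h_e(M'')-h_e(M)=\ell\big(\operatorname{coker}(K_e(M)\to K_e(M''))\big).
\]
For the given sequence, the right side depends only on the isomorphism class of $F^{e*}\cS$. It is therefore eventually periodic in $e$. Every finitely generated module has a finite resolution by reflexive modules, so the Grothendieck group of reflexive modules is $G_0(R)$. Thus $M\mapsto(h_e(M))_e$ defines a homomorphism from $G_0(R)$ to the $\mathbb{Q}$-vector space of rational sequences modulo eventually periodic ones.

Theorem~\ref{periodic}(1) for line bundles shows that the class group of $R$ is torsion. The class $[k]$ is torsion in $G_0(R)$, since $[R/(\fp,f)]=0$ for $\fp$ of height one and $f\in\fm\setminus\fp$. Each $[R/\fp]$ is then torsion as well, since a symbolic power of $\fp$ is principal. Hence $G_0(R)\otimes\mathbb{Q}$ is spanned by $[R]$, and $[F_*R]=p^2[R]$ in this space.

Since $h_e(F_*R)=h_{e+1}(R)$, the sequence $\pi_e=h_{e+1}(R)-p^2h_e(R)$ is eventually periodic. Put
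\[
\gamma(e)=-\sum_{j\geq0}p^{-2(j+1)}\pi_{e+j}.
\]
Then $\gamma$ is rational valued and eventually periodic, and $\gamma(e+1)-p^2\gamma(e)=\pi_e$. Therefore $h_e(R)-\gamma(e)=p^{2e}(h_0(R)-\gamma(0))$.
\end{proof}

Now let $R$ be any two-dimensional local ring of characteristic $p$ with residue field algebraic over $\Fp$. By the associativity formula \cite{Mon83}, a Hilbert--Kunz multiplicity over $R$ is an integer combination of Hilbert--Kunz multiplicities over the normalizations of the two-dimensional components of $\widehat R$. It is therefore rational.

\begin{corollary}\label{fte}
If $k$ is finite, then for every $n$ there is $q_0$ such that $(I^F)^{[q_0]}=I^{[q_0]}$ for all ideals $I$ generated by $n$ elements.
\end{corollary}

\begin{proof}
By Proposition~\ref{finite}, only finitely many syzygy bundles $\cE$ occur. For each of them form $\cW$ as in \eqref{W}. The isomorphism $F^*\cW\cong\cW$ gives a Frobenius action on the Artinian module $H^1(U,\cW)$. By the Hartshorne--Speiser--Lyubeznik theorem \cite{HS77,Lyu97,Sha07}, one power of this action kills all nilpotent elements. Hence one Frobenius pullback kills all nilpotent classes in $H^1(U,\cE)$. Now apply Lemma~\ref{dictionary}(1).
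\end{proof}

\section{Tight closure and plus closure}\label{plus}

We first record that plus closure descends from the completion. The argument is a standard use of approximation.

\begin{lemma}\label{descent}
Let $R$ be an excellent normal local domain, $N\subseteq R^b$ a submodule, and $u\in R^b$. If $u\in N(\widehat R)^+$, then $u\in NR^+$.
\end{lemma}

\begin{proof}
Write $u=\sum_{i=1}^as_in_i$ with $n_i\in N$, where $s_i$ is a root of a monic polynomial $P_i$ of degree $d$ over $\widehat R$. Let $Q_1,\dots,Q_a$ be monic polynomials of degree $d$ with indeterminate roots $z_{i,1},\dots,z_{i,d}$, and let $\tau$ be a row of $b$ variables. The product
\[
\prod_{(j_1,\dots,j_a)}\tau\cdot\Big(u-\sum_iz_{i,j_i}n_i\Big)
\]
is symmetric in the roots of each $Q_i$. Its vanishing as a polynomial in $\tau$ is thus a finite system of polynomial equations over $R$ in the coefficients of the $Q_i$. The $P_i$ give a solution in $\widehat R$. The henselization $R^h$ is excellent, so by Artin approximation \cite{Pop86} there is a solution in $R^h$.

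Let $\mathfrak{M}$ be a maximal ideal of $R^+$. Monic polynomials split over the local domain $R^+_{\mathfrak M}$. Hence this ring is henselian and receives a map from $R^h$. The product vanishes there, so one of its factors does, and $u\in NR^+_{\mathfrak M}$. As $\mathfrak M$ was arbitrary, $u\in NR^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(1)]
Let $N\subseteq R^b$ and $u\in N^*$. We may replace $R$ by its normalization. Membership in $NR^+$ can be checked after localizing at each maximal ideal of $R$, so we may assume that $R$ is local. If $\dim R\leq1$, then $R$ is regular and $u\in N$. Otherwise, Lemma~\ref{descent} allows us to assume that $R$ is a surface germ with residue field algebraic over $\Fp$.

By Theorem~\ref{periodic} we may replace $R$ by a cover on which the syzygy bundle of $N$ is trivial, say of rank $r$. By Lemma~\ref{dictionary} the class $\delta u\in H^1(U,\cO_U^r)=H^2_\fm(R)^r$ is tight. This means that its components lie in $0^*_{H^2_\fm(R)}$. By Theorem~\ref{smith} they all vanish on some cover $S$, and then $u\in NS$.
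\end{proof}

The examples in higher dimensions come from the following theorem of Totaro.

\begin{theorem}[{\cite{Tot09}}]\label{totaro}
For every prime $p$ there are a smooth projective surface $X$ over $\Fpbar$ and a smooth connected curve $C\subseteq X$ with $C^2=0$ such that $h^0(X,\cO_X(mC))=1$ for all $m\geq0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmA}(2)]
Take $X$ and $C$ as in Theorem~\ref{totaro}. A line bundle of degree zero on a curve over $\Fpbar$ is torsion. So for some $m\geq1$ there is a nowhere vanishing section $s$ of $\cO_C(mC)$. Put $L=\cO_X((m-1)C)$, which is nef. Let $\eta\in H^1(X,L)$ be the coboundary of $s$ for the sequence
\begin{equation}\label{curve}
0\to L\to\cO_X(mC)\to\cO_C(mC)\to0.
\end{equation}

Choose a very ample $\cO(1)$ such that $H^1(X,\cO(1))=0$ and $L^{\pm1}(1)$ are globally generated. The ring $R=\bigoplus_{j\geq0}H^0(X,\cO(j))$ is a normal domain of dimension three. A general map $L\oplus L^{-1}\to\cO(1)^3$ drops rank at only finitely many points. Its maximal minors are three elements of $R_2$. Let $I$ be the ideal they generate and $\mathcal{I}$ the associated ideal sheaf. The Hilbert--Burch complex
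\begin{equation}\label{HB}
0\to L\oplus L^{-1}\to\cO(1)^3\to\mathcal{I}(3)\to0
\end{equation}
is exact. Since $H^1(X,\cO(1))=0$, there is $u\in H^0(X,\mathcal{I}(3))\subseteq R_3$ with coboundary $(\eta,0)$.

We claim that $u\in I^*$. Fujita's vanishing theorem \cite{Fuj83} gives $j>0$ such that $H^1(X,L'(j))=0$ for every nef line bundle $L'$. Let $0\neq c\in R_j$. Frobenius is flat on $X$, and for the pullback of \eqref{HB} the coboundary of $cu^q$ is $(cF^{e*}\eta,0)$. This is zero because $H^1(X,L^q(j))=0$. Hence $cu^q\in I^{[q]}$ for all $q$.

Suppose that $u\in IS$ for a normal domain $S$ that is finite over $R$, of degree $n$. Let $U$ be the complement of the vertex in $\Spec(R)$, let $V$ be its preimage in $\Spec(S)$, and let $\rho\colon V\to X$ be the projection. The minors vanish in codimension at least two on the normal scheme $V$, so the Hilbert--Burch complex remains exact there. Since $u\in IS$, it follows that $\rho^*\eta=0$.

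The sequence \eqref{curve} also remains exact on $V$. So $\rho^*s$ lifts to a section $\sigma$ of $\rho^*\cO_X(mC)$. The norm of $\sigma$ is a section over $U$ of the pullback of $\cO_X(nmC)$, that is, an element of
\[
\bigoplus_{i\in\mathbb{Z}}H^0\big(X,\cO_X(nmC)\otimes\cO(i)\big).
\]
Locally $\sigma=s_0+gh$, where $s_0$ lifts $s$, $g$ defines $C$, and $h$ is integral over $\cO_U$. Therefore the norm restricts to $s^n$ over $C$. Its component with $i=0$ is then a section of $\cO_X(nmC)$ that does not vanish on $C$. This contradicts Theorem~\ref{totaro}, so $u\notin I^+$.

The ring $R$, the ideal $I$, and the elements $u$ and $c$ are defined over a finite field. The containments $cu^q\in I^{[q]}$ descend by faithful flatness, and $R^+$ is unchanged. For $d>3$, adjoin variables $t_1,\dots,t_{d-3}$. A relation $u\in IR[t]^+$ would give $u\in IR^+$ after reducing modulo a prime lying over $(t)$.
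\end{proof}

\section{Permanence of $F$-nilpotence and Frobenius closure}\label{permanence}

In this section $k=\Fpbar$ and $(R,\fm,k)$ is a surface germ.

\subsection{Quasi-\'etale covers}

The following lemma is a standard consequence of Artin--Schreier theory.

\begin{lemma}\label{AS}
Let $(S,\fn,k)$ be a surface germ. The following are equivalent:
\begin{enumerate}
\item $S$ is not $F$-nilpotent;
\item there is $0\neq\eta\in H^2_\fn(S)$ with $F(\eta)=\eta$;
\item $S$ has a Galois quasi-\'etale cover of degree $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A class fixed by Frobenius lies in $0^*_{H^2_\fn(S)}$, because a nonzero element killing it kills all its Frobenius iterates. Thus (2) implies (1). By \eqref{test}, $0^*_{H^2_\fn(S)}$ is a finite-dimensional $k$-vector space. A $p$-linear endomorphism of such a space is either nilpotent or has a nonzero fixed vector, so (1) implies (2).

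By Hensel's lemma, $F-1$ is surjective on $S$. The Artin--Schreier sequence therefore identifies $H^1_{\text{\'et}}(V,\mathbb{Z}/p)$ with the fixed classes in $H^1(V,\cO_V)=H^2_\fn(S)$. This shows that (2) and (3) are equivalent.
\end{proof}

\begin{theorem}\label{algebraic}
Conditions (1), (3), and (4) of Theorem~\ref{thmB} are each equivalent to the following: every tight class in every vector bundle on $U$ is nilpotent.
\end{theorem}

\begin{proof}
Lemmas~\ref{dictionary} and~\ref{realize} show that the stated condition is equivalent to (1).

Conditions (3) and (4) are equivalent by Lemma~\ref{AS}. Indeed, suppose that a quasi-\'etale cover has a Galois quasi-\'etale cover of degree $p$. Then the Galois closure of the latter over $R$ is quasi-\'etale of degree divisible by $p$. Conversely, if a Galois quasi-\'etale cover has degree divisible by $p$, then the fixed ring of an element of order $p$ is not $F$-nilpotent.

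Assume (3) and (4), and let $\eta\in H^1(U,\cE)$ be tight. Choose $a$ and $S$ as in Theorem~\ref{periodic}. The pullback of $F^{a*}\eta$ to $V$ is a tuple of elements of $0^*_{H^2_\fn(S)}$. Since $S$ is $F$-nilpotent, $F^{e*}\eta$ vanishes on $V$ for some $e\geq a$. The degree of $S$ over $R$ is prime to $p$, so the trace splits $R\to S$. Hence $F^{e*}\eta=0$.

Finally, suppose that a quasi-\'etale cover $S$ is not $F$-nilpotent, and take $\eta$ as in Lemma~\ref{AS}(2). Let $\cE$ be the pushforward of $\cO_V$ to $U$, so that $\eta\in H^1(U,\cE)$. Because $V\to U$ is \'etale, the relative Frobenius is an isomorphism $F^*\cE\cong\cE$. It carries $F^*\eta$ to $F(\eta)=\eta$. Thus all the classes $F^{e*}\eta$ are nonzero and have the same nonzero annihilator. So $\eta$ is tight and not nilpotent.
\end{proof}

\subsection{Extension of the residue field}

Over a transcendental field the Frobenius pullbacks of a bundle need not be periodic. They still lie in an algebraic family, and we will use this to produce periodic behavior over $k$.

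\begin{theorem}[{\cite{Hru04,Var18}}]\label{hrushovski}
Let $Z$ be a variety over $k$ and $C\subseteq Z\times Z$ an irreducible locally closed subset that dominates both factors. Suppose both are defined over a finite field $k_0$, and let $\phi$ be the Frobenius endomorphism of $Z$ over $k_0$. Then there are $n>0$ and $z\in Z(k)$ with $(z,\phi^n(z))\in C$.
\end{theorem}

The use of this theorem to find periodic points goes back to Fakhruddin \cite{Fak03}. We need a version for relations. A \emph{chain} for a subset $\cR\subseteq P\times P$ is a sequence of points $z_0,z_1,\dots$ with $(z_i,z_{i+1})\in\cR$ for all $i$.

\begin{lemma}\label{chain}
Let $P$ be a scheme of finite type over $k$ and let $\cR\subseteq P\times P$ be constructible. If $\cR$ has an infinite chain over an extension field of $k$, then it has one over $k$.
\end{lemma}

\begin{proof}
By the Nullstellensatz, $\cR$ has arbitrarily long chains over $k$. For $Z\subseteq P$ closed and $m\geq1$, let $\cR_{Z,m}\subseteq Z\times Z$ consist of the pairs joined by an $\cR$-chain having at least one and at most $m$ steps. This set is constructible. Call $Z$ \emph{recurrent} if some $\cR_{Z,m}$ has arbitrarily long chains. Then $P$ is recurrent. Choose a minimal recurrent $Z$ and a corresponding $m$.

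Suppose that $Z=Z_1\cup Z_2$ with $Z_1$ and $Z_2$ proper closed subsets. As $Z_2$ is not recurrent, there is a bound $b$ on the number of consecutive terms of an $\cR_{Z,m}$-chain that lie in $Z_2$. Then $\cR_{Z_1,m(b+1)}$ has arbitrarily long chains, contrary to minimality. So $Z$ is irreducible.

Write $\cR_{Z,m}$ as a finite union of irreducible locally closed sets. If none dominates both factors, then a proper closed subset $Z'\subset Z$ contains at least one member of every pair in $\cR_{Z,m}$. Then $\cR_{Z',2m}$ has arbitrarily long chains, which is again impossible. So one of these sets, say $C$, dominates both factors.

Take $z$ and $n$ as in Theorem~\ref{hrushovski}. Since $C$ is defined over $k_0$, the sequence $z,\phi^n(z),\phi^{2n}(z),\dots$ is an infinite $C$-chain. It refines to an infinite $\cR$-chain over $k$.
\end{proof}

\begin{theorem}\label{extension}
Let $K\supseteq k$ be algebraically closed and put $R_K=R\,\widehat\otimes_kK$. If every tight class over $R$ is nilpotent, then every tight class over $R_K$ is nilpotent.
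\end{theorem}

\begin{proof}
Write $R=\widehat{B_\fn}$ with $B$ a finitely generated normal $k$-algebra. Then $R_K$ is a completion of $B\otimes_kK$, so it is a surface germ. We also write $\fm$ for its maximal ideal.

On the punctured spectrum of either ring, a class $\eta\in H^1(\cE)$ corresponds to an extension
\[
0\to\cE\to\cG\xrightarrow{\ \lambda\ }\cO\to0,
\]
and $\Ann(\eta)$ is the image $\mathfrak{a}(\lambda)$ of $\lambda$ on global sections. Call two surjections from vector bundles onto $\cO$ \emph{equivalent} if each factors through the other. Equivalent surjections have the same ideal $\mathfrak{a}(\lambda)$, and their Frobenius pullbacks are equivalent.

Suppose that some class over $R_K$ is tight and not nilpotent. Let $\lambda_e\colon\cG_e\to\cO$ correspond to its $e$th Frobenius pullback, and let $r$ be the common rank of the $\cG_e$. By \eqref{test} there is $t$ such that every $\lambda=\lambda_e$ satisfies
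\begin{equation}\label{admissible}
\fm^t\subseteq\mathfrak{a}(\lambda)\subseteq\fm.
\end{equation}

We will use the following consequences of generic freeness \cite[\S6.9 and \S9.4]{EGA}. Let $P$ be of finite type over $k$, and let finitely many coherent sheaves and maps be given on $P\times\Spec(B)$. After replacing $P$ by the disjoint union of finitely many affine strata, the formation of kernels, cokernels, and $\mathcal{H}om$ commutes with passage to fibers. In particular, the locus in $P$ where a given section lies in the image of a given map, in the stalk of the fiber at $\fn$, is constructible. Membership in an image can be tested after completion.

\emph{Step 1: the $\lambda_e$ lie in one family, up to equivalence.}
Let $M_e$ be the module of sections of $\cG_e$, and let $x,y\in R_K$ be as in Lemma~\ref{faithful}. The modules $M_e/(x,y)M_e$ all have the same length $l$. They are therefore $K$-points of the $k$-scheme $P_0$ of $B/\fn^l$-module structures on an $l$-dimensional vector space.

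Take the kernel of a free presentation of the universal module, and add a free module of rank $r$. After stratifying $P_0$, this gives a coherent sheaf $\mathcal{Z}$ on $P_0\times\Spec(B)$ whose completed fibers $Z$ are reflexive. We may also arrange that there are maps $\mu_1,\dots,\mu_s\colon\mathcal{Z}\to\cO$ that generate the dual of every fiber. By Lemma~\ref{summand} and Krull--Schmidt, each $M_e$ is a summand of such a module $Z$. Extending $\lambda_e$ by zero gives an equivalent map $\lambda=\sum a_i\mu_i\colon Z\to R_K$, with $a_i\in R_K$.

Only the residues of the $a_i$ modulo $\fm^{t+1}$ matter. Indeed, let $b_1,\dots,b_s\in\fm^{t+1}$. By \eqref{admissible} we can write $b_i=\lambda(v_i)$ with $v_i\in\fm Z$. Then
\[
\lambda+\sum b_i\mu_i=\lambda\circ\Big(1+\sum v_i\mu_i\Big),
\]
and $1+\sum v_i\mu_i$ is an automorphism of $Z$ by Nakayama's lemma. So we may take each $a_i$ in $W\otimes_kK$, for a fixed finite-dimensional subspace $W\subseteq B$ that maps onto $B/\fn^{t+1}$.

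Put $P=P_0\times W^s$. We obtain a family of maps $\lambda_z\colon Z_z\to\cO$ parametrized by $z\in P$, and points $z_e\in P(K)$ such that $\lambda_{z_e}$ is equivalent to $\lambda_e$.

\emph{Step 2: Frobenius pullback is a constructible relation.}
Let $\cR$ be the set of pairs $(z,z')$ such that $\lambda_z$ and $\lambda_{z'}$ satisfy \eqref{admissible} and $F^*\lambda_z$ is equivalent to $\lambda_{z'}$. Condition \eqref{admissible} is constructible. Pullback by the absolute Frobenius commutes with restriction to fibers, so the maps $F^*\lambda_z$ also form a family over $P$. Writing $(-)^\vee$ for the dual module, equivalence means that $F^*\lambda_z$ lies in the image of
\[
\Hom(F^*Z_z,Z_{z'})\xrightarrow{\ \lambda_{z'}\ }(F^*Z_z)^\vee
\]
and that $\lambda_{z'}$ lies in the image of
\[
\Hom\big(Z_{z'},(F^*Z_z)^{\vee\vee}\big)\xrightarrow{\ F^*\lambda_z\ }Z_{z'}^\vee.
\]
Both conditions are constructible, so $\cR$ is constructible.

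\emph{Step 3: conclusion.}
The points $z_e$ form an infinite $\cR$-chain over $K$. By Lemma~\ref{chain} there is an infinite chain $w_0,w_1,\dots$ over $k$. Then $F^{e*}\lambda_{w_0}$ is equivalent to $\lambda_{w_e}$, so it satisfies \eqref{admissible} for every $e$. The class over $R$ corresponding to $\lambda_{w_0}$ is therefore tight and not nilpotent. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Conditions (1), (3), and (4) are equivalent by Theorem~\ref{algebraic}, and (2) implies (1). Assume (1). Theorems~\ref{algebraic} and~\ref{extension} and Lemma~\ref{dictionary} give (2) when $K$ is algebraically closed. For arbitrary $K$, the map $R\,\widehat\otimes_kK\to R\,\widehat\otimes_k\overline K$ is a faithfully flat map of domains. Membership in tight closure ascends along it, and membership in Frobenius closure descends.
\end{proof}

We finish with the cubical cones.

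\begin{corollary}\label{cubic}
Let $K$ be a field of characteristic $p\equiv2\pmod3$. Over the ring $K[[x,y,z]]/(x^3+y^3+z^3)$, tight closure equals Frobenius closure for all ideals and all finitely generated modules.
\end{corollary}

\begin{proof}
By faithfully flat descent we may assume $K\supseteq k$. It then suffices to verify condition (4) of Theorem~\ref{thmB} for $R=k[[x,y,z]]/(x^3+y^3+z^3)$. Let $Y$ be the blowup of $\fm$. It is regular, and its exceptional curve $E$ is the Fermat cubic, which is a supersingular elliptic curve. A generator $\omega$ of the canonical module of $R$, viewed as a rational $2$-form, has divisor $-E$ on $Y$.

Let $S$ be a Galois quasi-\'etale cover. Then $\omega$ generates the canonical module of $S$. On the minimal resolution $Y'$ of $\Spec(S)$ its divisor is $-\sum b_iE_i$, where the $E_i$ are the exceptional curves. Since $K_{Y'}$ is relatively nef, every $b_i\geq0$.

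Consider an extension of the valuation $\operatorname{ord}_E$ to $S$. Its residue field contains $k(E)$, so it is not rational. Hence the valuation is given by one of the curves on $Y'$, say $E_0$, and $p_a(E_0)\geq1$. Adjunction gives
\[
0\leq(K_{Y'}+E_0)\cdot E_0=(1-b_0)E_0^2-\sum_{i\neq0}b_iE_i\cdot E_0\leq(1-b_0)E_0^2.
\]
Since $E_0^2<0$, we get $b_0\geq1$. So $\omega$ has a pole along $E_0$.

At the generic point of $E$, the form $\omega$ is a unit multiple of $(dt/t)\wedge dw$. Here $t$ is a uniformizer and $w$ lifts a separating element $\overline w$ of $k(E)$. If $n$ is the ramification index at $E_0$, then this form has a pole along $E_0$ only when $n\,d\overline w\neq0$ in $\Omega_{k(E_0)/k}$. Thus $p\nmid n$ and $k(E_0)/k(E)$ is separable. In other words, $S$ is tamely ramified along $E$.

Let $\widetilde E$ be the reduced preimage of $E$ in the normalization of $Y$ in $S$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, $\widetilde E$ is \'etale over $E$. It is connected by Zariski's connectedness theorem. Hence $S$ has degree $n\cdot\deg(\widetilde E/E)$ over $R$. A connected \'etale cover of a supersingular elliptic curve has degree prime to $p$, which proves (4).
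\end{proof}

\end{document}
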